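\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\def\C{\mathbb C}\def\PP{\mathbb P}\def\O{\mathcal O}
\def\D{\mathcal D}\def\E{\mathcal E}\def\A{\mathcal A}
\def\U{\mathcal U}\def\M{\mathcal M}\def\T{\mathcal T}\def\LL{\mathcal L}
\begin{document}
\title{\bf Quantization of Lagrangian Fiber Bundles\\ by Differential Operators}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A symplectic variety can be the cotangent bundle of a smooth affine variety in many ways. We show that the ring of differential operators on half-forms does not depend on the choice. Exact symplectic isomorphisms of cotangent bundles lift functorially to these rings, and up to closed one-forms all isomorphisms of the rings arise in this way. The completeness of the Hamiltonian flows is essential. We construct a polynomial Lagrangian fiber bundle on $\C^8$ none of whose fibers is the arithmetic support of a $\D$-module, and a Lagrangian copy of $\C^2$ in $\C^4$ with the same property. This disproves Kontsevich's conjecture on the quantization of Lagrangian subvarieties.
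\end{abstract}

\section{Introduction}

An integrable system without singularities is a fiber bundle $\pi:M\to B$ with Lagrangian fibers. Its integrals are the functions on $B$. Assuming that the flows are complete, Reshetikhin and Yakimov \cite{RY} determined the star products in which quantum corrections can make these integrals commute. The corrections are formal series in the Planck constant, and they remain so in the algebraic theory of Garay and van Straten \cite{GS}.

In algebraic geometry the basic Lagrangian fiber bundle with complete flows is the cotangent bundle of a smooth affine variety $B$. It has a quantization that is not formal. This is the ring $\D(B)$ of differential operators on half-forms, or its Rees algebra $\D_h(B)$, which is polynomial in $h$. Each fiber is quantized too, by a module of delta functions. Kontsevich \cite{Ko} explained what it means for a module to quantize an arbitrary Lagrangian subvariety $L$. Modulo a prime, the center of $\D(B)$ is the ring of functions on $T^*B$, and the module should be supported on $L$. One then calls $L$ its \emph{arithmetic support}; see Sect.~2.2.

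A symplectic variety usually has many Lagrangian fibrations. This leads to two questions.
\begin{enumerate}
\item Suppose $T^*B_1$ is also the cotangent bundle of $B_2$. Can the quantum corrections to the new integrals be chosen to terminate, and do the two fibrations give the same ring?
\item Can the fibers still be quantized when the flows are incomplete? More generally, is every Lagrangian copy of affine space an arithmetic support?
\end{enumerate}

For $B_1=B_2=\C^n$, Question 1 is the lifting problem in the conjecture of Belov-Kanel and Kontsevich on the Weyl algebra. They solved it for tame automorphisms \cite{BK}, and Kanel-Belov, Elishev and Yu \cite{KEY} have proposed a proof by tame approximation. Over a general base there is no tame group to approximate with. What is known there is the opposite implication: Tikaradze \cite{Ti} proved that varieties with Morita equivalent rings of ordinary differential operators have symplectomorphic cotangent bundles.

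As to Question 2, Kontsevich \cite[Conjecture 5]{Ko} predicted that every smooth Lagrangian subvariety with $H_1(L,\mathbb Z)=0$ is an arithmetic support of multiplicity one. The main theorem of Dodd's preprint \cite{Do} asserts this whenever $H^1_{dR}(L)=0$ and $\mathrm{Pic}\,L=0$, in particular for affine spaces.

We answer the first question positively and the second negatively. Call $\phi:T^*B_1\to T^*B_2$ \emph{exact} if the Liouville forms satisfy $\lambda_1=\phi^*\lambda_2+dS$ for a regular function $S$. The \emph{twist} by a closed one-form $\gamma$ is the automorphism of $\D(B)$ that fixes functions and adds $\gamma(v)$ to the Lie derivative along $v$.

\begin{theorem}\label{tA}
Let $B_1,B_2$ be smooth connected affine varieties over $\C$.

(i) Every exact symplectic isomorphism $\phi:T^*B_1\to T^*B_2$ has a canonical lift to an isomorphism of $\C[h]$-algebras $\hat\phi:\D_h(B_2)\to\D_h(B_1)$. The lifts respect composition. At $h=1$ the lift induces $\phi^*$ on the centers modulo almost all primes.

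(ii) Every isomorphism $\D(B_2)\to\D(B_1)$ is a twist followed by $\hat\phi|_{h=1}$ for some $\phi$. The algebras $\D(B_1)$ and $\D(B_2)$ are isomorphic if and only if $T^*B_1$ and $T^*B_2$ are isomorphic symplectic varieties.
\end{theorem}

\begin{theorem}\label{tB}
(i) There is a closed Lagrangian subvariety $L\cong\C^2$ of $T^*\C^2$ that is not the arithmetic support, with any multiplicity, of a finitely generated $\D$-module.

(ii) There is a polynomial Lagrangian fiber bundle $T^*\C^4\to\C^4$, trivial with fiber $\C^4$, all of whose fibers have this property.
\end{theorem}

The surface $L$ is given by the explicit formula \eqref{plane}. It disproves Kontsevich's conjecture. It also contradicts the main theorem of \cite{Do} as stated; we have not located the step of that proof which fails. By Theorem \ref{tA}, no polynomial symplectomorphism carries $L$ to a linear subspace. The proof of (ii) also yields a Poisson endomorphism in four variables that is not induced, on the centers, by any endomorphism of the Weyl algebra.

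To prove Theorem \ref{tA} we degenerate the variety along the first fibration and quantize along the second. Termination of the corrections becomes an extension problem in codimension two. We show that in codimension two the two degenerations differ by Atiyah flops, and that star products extend across such flops. The obstruction in Theorem \ref{tB} comes from the first Painlev\'e equation.

Sect.~2 contains definitions and two extension lemmas. The flops are constructed in Sect.~3 and the lifts in Sect.~4. Sect.~5 completes the proof of Theorem \ref{tA}. Sect.~6 proves Theorem \ref{tB} and uses only Sects.~2.1 and 2.2.

\section{Differential operators and star products}

\subsection{Basic notions}
The algebra $\D(B)$ is generated by $\O(B)$ and elements $\ell_v$, depending $\C$-linearly on a vector field $v$, with relations
\begin{equation}\label{rel}
[\ell_v,f]=v(f),\qquad[\ell_v,\ell_w]=\ell_{[v,w]},\qquad \ell_{fv}=\tfrac12(f\ell_v+\ell_vf).
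\end{equation}
A volume form identifies it with the ordinary ring of differential operators. It is filtered by order, with associated graded ring $\O(T^*B)$, and $\D_h(B)=\bigoplus_j h^j\D^{\le j}(B)$. Transposition is the anti-automorphism $f^*=f$, $\ell_v^*=-\ell_v$.

Following \cite{Ka,PS}, we add a variable $t$ and use transposition to remove ambiguities. Put
\[
\E(B)=\D(B\times\C)[\partial_t^{-1}],\qquad X(B)=\{\theta\ne0\}\subset T^*(B\times\C),
\]
where $\theta$ is the symbol of $\partial_t$. Then $\mathrm{gr}\,\E(B)=\O(X(B))$. A \emph{symbol of order $m$} is a function on $X(B)$ that is homogeneous of weight $m$ along the fibers. Setting $h=\partial_t^{-1}$ identifies $\D_h(B)$ with the elements of order $\le0$ that commute with $\partial_t$.

Dividing covectors by $\theta$ identifies $X(B)$ with $T^*B\times\C\times\C^\times$, with Liouville form $\theta(\lambda+dt)$. An exact isomorphism $\phi$ therefore gives an isomorphism
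\begin{equation}\label{cont}
X(B_1)\to X(B_2),\qquad(m,t,\theta)\mapsto(\phi(m),t+S(m),\theta),
\end{equation}
which preserves the Liouville form and the order of symbols.

We grade $\E(B)$ and $\O(X(B))$ by \emph{degree}: $\deg t=1$, $\deg\partial_t=\deg\theta=-1$, and elements of $\D(B)$ and their symbols have degree $0$. For an inhomogeneous element, $\deg$ is the highest degree that occurs. Then
\begin{equation}\label{low}
\text{a nonzero symbol of order $m$ has degree at least $-m$.}
\end{equation}
Call a symbol of order $m$ \emph{basic} if its degree is at most $1-m$. Functions and vector fields on $B$ are basic, as are $t$ and $\theta^{\pm1}$, and together they generate $\O(X(B))$.

An operator $a$ of order $\le m$ is \emph{symmetric} if $a^*=(-1)^ma$. Two symmetric operators with the same symbol of order $m$ differ by an operator of order $\le m-2$. By \eqref{low} they are equal if both have degree $\le1-m$.

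\subsection{Reduction modulo primes}
Any finite collection of algebraic data is defined over a finitely generated ring $R\subset\C$ containing $\frac12$. A statement holds \emph{for almost all $k$} if $R$ can be chosen so that it holds over every finite residue field $k$ of $R$. An identity valid for almost all $k$ is valid over $\C$.

Let $p=\mathrm{char}\,k$ and define $\D(B_k)$ by \eqref{rel}. The formulas
\[
\kappa(f)=f^p,\qquad\kappa(v)=\ell_v^p-\ell_{v^{[p]}}
\]
define a ring isomorphism from $\O(T^*B_k)$ onto the center of $\D(B_k)$ \cite{BMR}. Likewise $\kappa$ identifies $\O(X(B_k))$ with the center of $\E(B_k)$. If $g$ is a symbol of order $m$, then $\kappa(g)$ has symbol $g^p$, and $\kappa(g)^*=(-1)^m\kappa(g)$. The map $\kappa$ multiplies degrees by $p$.

A finitely generated $\D(B)$-module $\M$ has \emph{arithmetic support} $L$ if, for almost all $k$, the support of $\M_k$ over the center is $L_k$. Twisting by $dS$ translates the support by $dS$, because $(\partial+\partial S)^p=\partial^p+(\partial S)^p$ for a coordinate derivation $\partial$.

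\subsection{Extension of star products}
A \emph{DQ-algebra} on a complex manifold is a sheaf of algebras glued from bidifferential star products on $\O[[\hbar]]$ by differential equivalences $\mathrm{id}+O(\hbar)$. If it extends across an analytic set of codimension $\ge2$, the extension is its direct image. So local extensions glue.

\begin{lemma}\label{lext}
Let $Y$ have coordinates $u_1,\dots,u_r$, and let $G\subset Y$ be analytic of codimension $\ge2$. A DQ-algebra $\A$ on $Y\setminus G$ extends to $Y$ if every $u_i$ lifts to a section $\hat u_i$ of $\A$.
\end{lemma}
\begin{proof}
Send the monomial $u^\alpha$ to the ordered product $\hat u^\alpha$. In a local trivialization, the coefficient of $\hbar^l$ is a linear map $T_l:\C[u]\to\O$. It sends $(u-u(y))^\alpha$ to a function vanishing at $y$ once $|\alpha|$ exceeds a bound depending on $l$. Indeed, only boundedly many factors are differentiated or replaced by correction terms. So $T_l$ is a differential operator, and we obtain an isomorphism $\O[[\hbar]]\to\A$ on $Y\setminus G$. The coefficients of the resulting star product extend by Hartogs' theorem.
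\end{proof}

Let $\C^\times$ act with weights $(1,1,-1,-1,0)$ on the set of $(a_0,a_1,b_0,b_1,w)$ with $|a_ib_j|<\epsilon$ and $|w|<\epsilon$, where $w$ is a vector. Let $\U^-$ and $\U^+$ be the quotients of the subsets $a\ne0$ and $b\ne0$. They coincide away from $G^-=\{b=0\}$ and $G^+=\{a=0\}$. The passage from $\U^-$ to $\U^+$ is the \emph{Atiyah flop}.

\begin{lemma}\label{lflop}
The restriction of a DQ-algebra $\A$ from $\U^-$ to $\U^-\setminus G^-$ extends to $\U^+$.
\end{lemma}
\begin{proof}
The charts $a_i\ne0$ of $\U^-$ and their intersection are Stein. Lift $a_1/a_0$ to a section of $\A$ on the intersection. Use it to glue a left $\A$-module, locally free of rank one, that reduces to $\O(-1)$.

We have $H^1(\U^-,\O)=H^1(\U^-,\O(-1))=0$. Hence the functions $a_ib_j$ and $w$ lift to $\A$, and the sections $b_j$ lift to sections $\hat b_j$ of the module. Where $b_0\ne0$, the section $\hat b_0$ generates the module, so $\hat b_1=\hat c\,\hat b_0$ for a lift $\hat c$ of $b_1/b_0$. Now $b_1/b_0,\ a_0b_0,\ a_1b_0,\ w$ are coordinates on the chart $b_0\ne0$ of $\U^+$, and Lemma \ref{lext} applies. The other chart is the same.
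\end{proof}

\section{Degenerations of symplectic manifolds and their flops}

A \emph{model} is a complex manifold $Y$ of dimension $2N+1$ with a holomorphic function $\tau$ and a Poisson structure, subject to two conditions.
\begin{itemize}
\item The function $\tau$ is a submersion off $Y_0=\{\tau=0\}$. The divisor $Y_0$ is reduced, and its components are smooth and meet transversally, at most two at a point.
\item The Poisson bivector is a nondegenerate section of $\wedge^2\T$, where $\T$ is the sheaf of vector fields that annihilate $\tau$.
\end{itemize}
The sheaf $\T$ is locally free of rank $2N$. Where $\tau=ab$, it is spanned by $a\partial_a-b\partial_b$ and the remaining coordinate fields.

Let $\Lambda$ be the double locus of $Y_0$, and let $\omega$ be the symplectic form on the fibers of $\tau$ away from $\Lambda$. On a component $F$ of $Y_0$, Hamiltonian flows preserve $\Lambda$, and $\omega$ is a closed logarithmic form. So near a point of $\Lambda=\{a=0\}\subset F$,
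\begin{equation}\label{log}
\omega=\frac{da}a\wedge d\mu+\beta
\end{equation}
with $\mu$ and $\beta$ holomorphic. The form $\omega^N\wedge d\tau$ extends to a volume form on $Y$. Consequently a holomorphic Poisson map between models of equal dimension that preserves $\tau$ is a local isomorphism.

The aim of this section is the following theorem. For a meromorphic map $\iota$ we write $\iota(z)$ for the compact set of its values at $z$.

\begin{theorem}\label{tloc}
Let $U$ and $Y$ be models of dimension $2N+1$, with $U_0$ smooth, and let $Z$ be a smooth hypersurface of $U_0$. Let $\iota:U\dashrightarrow Y$ be a meromorphic Poisson map that preserves $\tau$ and is holomorphic off $Z$. Assume:

(a) there are meromorphic functions $\chi_1,\dots,\chi_{2N}$ on $Y$, holomorphic off $Y_0$, whose pullbacks together with $\tau$ are coordinates on $U$;

(b) $\iota(z)\cap\Lambda$ is finite for general $z\in Z$.

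Then for every DQ-algebra $\A$ on $Y$ there is a point of $Z$ near which $\iota^{-1}\A$ extends across $Z$.
\end{theorem}

The proof resembles the passage between Kulikov models of degenerating K3 surfaces by elementary modifications \cite{Ku}.

We shall repeatedly replace $U$ by a small neighborhood of a general point $z\in Z$. We may thus assume that $\iota$ is resolved by a sequence of blowups $\rho:\tilde U\to U$ whose centers map isomorphically onto $Z$. Put $\psi=\iota\rho$. Each exceptional divisor $D$ is a $\PP^1$-bundle over $Z$, with fibers $D_z$. Call $D$ \emph{essential} if $\psi(D_z)$ is a curve.

Let $P=\sum n_FF$ be the least effective divisor that bounds the poles of all $\chi_i$. By (b), an essential divisor is mapped into exactly one component $F$ of $Y_0$. We call $n_F$ its \emph{level}.

\subsection{Curves of negative degree}

\begin{lemma}\label{lneg}
If $\iota$ is not holomorphic at a general $z\in Z$, then $P\cdot\psi(D_z)<0$ for some essential $D$.
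\end{lemma}
\begin{proof}
Off $Z$ the map $\iota$ is a local isomorphism, so by (a) the $\chi_i$ are holomorphic near its image. Hence $\psi^*P$ is effective and exceptional.

Suppose it is zero. Then $(\chi,\tau)$ is a holomorphic map to $U$ near the connected set $\iota(z)$. It inverts $\iota$ on an open set, so it is Poisson, and therefore a local isomorphism. Since it sends $\iota(z)$ to $z$, the set $\iota(z)$ is a point, contrary to the hypothesis.

Thus $\psi^*P\ne0$. Over a surface transversal to $Z$, the intersection form of the curves $D_z$ is negative definite. So $\psi^*P\cdot D_z<0$ for some $D$.
\end{proof}

\begin{proposition}\label{pcurve}
Let $z$ be general, let $C=\psi(D_z)\subset F$, and suppose $P\cdot C<0$. Then $C$ is a smooth rational curve that meets $\Lambda$ once and transversally. There is a hypersurface $G\subset F$ containing $\psi(D)$, with $G\cdot C=-1$, which near $C$ is a product of $C$ and a ball. Any curve $\psi(D'_z)\subset G$ that meets this product is one of its fibers.
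\end{proposition}
\begin{proof}
The curve $C$ meets $\Lambda$, since otherwise $P$ would be a multiple of $\mathrm{div}\,\tau$ near $C$.

One of $1,\chi_1,\dots,\chi_{2N}$ restricts to a nonzero section of $\O(P)|_F$. Some component $G$ of its zero divisor has $G\cdot C<0$. Then $G$ contains all the curves $\psi(D_{z'})$, and by (b) it does not lie in $\Lambda$.

(1) \emph{The curve is a characteristic of $G$.} The identity $\psi^*\omega=\rho^*\omega$ holds on the fibers $\tau\ne0$, and by continuity on $D$. On $D$ the right side is pulled back from $Z$. It has rank $2N-2$, and its two-dimensional kernel contains the direction of $D_z$.

The kernel of $d(\psi|_D)$ lies in this kernel and generically does not contain that direction. So $\psi:D\to G$ has generic rank $2N-1=\dim G$. For general $z$, therefore, $C$ does not lie in the singular locus of $G$ and is tangent to the kernel of $\omega|_G$. The same argument applies to every essential $D'$ with $\psi(D')\subset G$. As $z$ is general, this covers all curves $\psi(D'_z)\subset G$.

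(2) \emph{Counting zeros.} Let $g$ be a local equation of $G$ and $H_g$ its Hamiltonian vector field on $F$. By (1), $H_g$ is tangent to $C$ and generically nonzero on it. Its flow lifts to the normalization $\nu:\PP^1\to C$. Since $H_{ug}=uH_g$ on $G$, we obtain a nonzero map
\[
\nu^*\O(-G)\to T\PP^1 .
\]
It has $2+G\cdot C\le1$ zeros, counted with multiplicity. It vanishes over every point of $C$ fixed by the flow, in particular over $C\cap\Lambda$. Hence $G\cdot C=-1$, there is exactly one point over $C\cap\Lambda=\{o\}$, and the zero there is simple. Also $H_g\ne0$ along $C\setminus o$, so $G$ is smooth there.

(3) \emph{The point $o$.} Let $a$ be an equation of $\Lambda$ in $F$. The function $H_g(a)/a$ is holomorphic. It is nonzero at $o$, because the zero in (2) is simple. It also equals $-(H_a/a)(g)$, and $H_a/a$ is a holomorphic vector field tangent to $\Lambda$. So $G$ is smooth at $o$ and transversal to $\Lambda$.

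Take a point of $D_z$ over $o$. Since $z$ is general, near this point $\psi^*a=s^j$ on $D$, where $\{s=0\}$ is smooth and locally isomorphic to $Z$. The pullback of \eqref{log} to $D$ is holomorphic. Hence $\psi^*\mu=\mathrm{const}+s\mu_1$, and
\[
\psi^*\omega=j\,ds\wedge d\mu_1+\psi^*\beta .
\]
On $\{s=0\}$ the first term vanishes, so $\psi^*\beta$ has rank $2N-2$ there. Thus $\psi$ maps $\{s=0\}$ onto a neighborhood of $o$ in $G\cap\Lambda$, which has dimension $2N-2$. Every point of the image is an isolated intersection of $\Lambda$ with a curve invariant under $H_g$. Therefore $H_g$ vanishes on $G\cap\Lambda$ near $o$. So $H_g/a$ is a holomorphic vector field on $G$, transversal to $\Lambda$.

The characteristic foliation of $G$ is thus regular near $C$, and $C\cong\PP^1$ is a leaf. By Reeb stability the nearby leaves form a proper smooth family of rational curves. Such a family is locally trivial.
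\end{proof}

Let $F'$ be the second component of $Y_0$ through $o$. Then $F'\cdot C=1$ and $F\cdot C=-1$. Hence
\begin{equation}\label{drop}
n_{F'}-n_F=P\cdot C<0 .
\end{equation}

\subsection{Construction of the flops}

\begin{lemma}\label{lstd}
A neighborhood of $C$ in $Y$ is isomorphic to $\U^-$, with $G=G^-$, $F=\{b_0=0\}$, $F'=\{a_0=0\}$ and $\tau=a_0b_0$.
\end{lemma}
\begin{proof}
Work near $C$, where $G=\PP^1\times W$. Along each fiber, the normal bundle of $G$ in $Y$ is an extension of $\O(-1)$ by $\O(-1)$, hence is $\O(-1)^2$. The blowup of $G$ has exceptional divisor $\PP^1\times\PP^1\times W$, with conormal bundle $\O(1,1)$.

Fujiki's theorem \cite{Fu} says that a divisor can be blown down along a proper map if its conormal bundle is relatively ample and all positive powers of that bundle have vanishing $R^1$. We obtain a proper map $c$, defined near $C$ in $Y$, that contracts $G$ to $W$.

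Let $I$ be the ideal of $C$ and $\LL=\O(F')$. We have $I/I^2\cong\O(1)^2\oplus\O^{2N-2}$. The theorem on formal functions gives $R^1c_*(I^j\otimes\LL^i)=0$ near $c(C)$, for $j\ge0$ and $i\ge-1$.

Let $a_0$ be the canonical section of $\LL$, and put $b_0=\tau/a_0$. By the vanishing just proved, near $C$ there are sections $a_1$ of $\LL$, $b_1$ of $I\otimes\LL^{-1}$ and $w_1,\dots,w_{2N-2}$ of $I$ with the following properties. The sections $a_0,a_1$ form a basis of $H^0(C,\LL)$, and $b_0,b_1,w$ give the above splitting of $I/I^2$. The map $(a,b,w)$ to $\U^-$ is injective on $C$ and a local isomorphism along $C$. So it is an isomorphism near $C$. It sends $G$ to $G^-$, because all compact curves of $\U^-$ lie in $G^-$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tloc}]
If $\iota$ is holomorphic at $z$, it is a local isomorphism there, and we are done. Otherwise take $D$ and $C$ from Lemma \ref{lneg} and the chart from Lemma \ref{lstd}.

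By the last assertion of Proposition \ref{pcurve}, $w$ takes only countably many values on $\iota(z)\cap G^-$. Choose a smaller radius $\epsilon$ such that $\iota(z)$ misses the compact set $\{b=0,\ |w|=\epsilon\}$. Remove this set from $Y$ and shrink $U$. Now $G^-=\{b=0,\ |w|<\epsilon\}$ is closed in $Y$, and replacing $\U^-$ by $\U^+$ gives a manifold $Y^+$.

On $\U^+$ we still have $\tau=a_0b_0$. The Poisson bivector extends across $G^+$ and remains nondegenerate, because $G^+$ has codimension two. So $Y^+$ is a model. By Lemma \ref{lflop} it carries a DQ-algebra $\A^+$ equal to $\A$ off $G^+$.

Let $\iota^+:U\dashrightarrow Y^+$ be the induced map. The set $\rho(\psi^{-1}G^-)$ is a proper analytic subset of $U_0$, so near a general point of $Z$ it is contained in $Z$. Near such a point $\iota^+$ is holomorphic off $Z$, and the pullbacks of $\A$ and $\A^+$ agree. Condition (a) persists.

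Resolve $\iota^+$ by further blowups of $\tilde U$, and consider a divisor that is essential for $\iota^+$. If $\psi$ does not map it into $G^-$, it was already essential for $\iota$, with the same level. Otherwise its fibers are now mapped onto fibers of $G^+\subset F'$, and its level is $n_{F'}$. In both cases its curves do not lie in the double locus, so (b) persists.

The divisor $D$ is mapped into $G^-$. By \eqref{drop}, the number of essential divisors of level $n_F$ has dropped, and no higher level has gained any. Levels are nonnegative integers. So these numbers, read from the highest level down, decrease in a well-founded lexicographic order, and the process stops.
\end{proof}

\section{Existence of lifts}

Fix $\phi$ and $S$, and identify $X(B_1)$ with $X(B_2)$ by \eqref{cont}. Call this variety $X$. Put $B=B_2\times\C$ and $N=\dim B$, so that $X\subset T^*B$. The degree on $\O(X)$ will always be the one defined by $B_1$.

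\begin{theorem}\label{tlift}
There is a homomorphism $\Phi:\E(B_2)\to\E(B_1)$ that preserves order, symbols, transposition and $\partial_t$. If $a$ is a function or a Lie derivative on $B$, then $\Phi(a)$ has the same degree as the symbol of $a$.
\end{theorem}

We first construct two models. We then use them to filter the algebra of the second fibration by the degree of the first.

\subsection{Construction of two models}
For an integer $e\ge1$ put $t'=\tau^et$ and $\theta'=\tau^{-e}\theta$, where $t$ is the coordinate belonging to $B_1$. Let
\[
M=T^*B_1\times\mathrm{Spec}\,\C[t',\theta'^{\pm1},\tau].
\]
This is a smooth affine model whose part over $\tau\ne0$ is $X\times\C^\times$. A function $g\in\O(X)$ has degree $\le j$ exactly when $\tau^{ej}g$ is regular on $M$. The Liouville form $\lambda$ of $X$ is regular on $M$ modulo $d\tau$.

\begin{proposition}\label{pmodel}
For some $e$ there is a smooth variety $\bar B$ over $\C_\tau$, equal to $B\times\C^\times$ over $\tau\ne0$, with the following properties. The total space $Y$ of the dual of $\T_{\bar B}$ is a model. The inclusion $X\times\C^\times\subset Y$ extends to an \'etale map $\iota:M\setminus\Sigma\to Y$, where $\Sigma\subset M_0$ is closed of codimension $\ge2$ in $M$. Near a general point of each component $Z\subset\Sigma$ of codimension two, $\iota$ satisfies the hypotheses of Theorem \ref{tloc}.
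\end{proposition}
\begin{proof}
Start with $e=1$. Embed $B$ in an affine space by functions $b_i$ of degree $\le d$. Let $B^0$ be the closure of the image of $B\times\C^\times$ under $(\tau^db_i,\tau)$. The projection extends to a morphism $M\to B^0$, flat over $\tau\ne0$.

By Raynaud--Gruson \cite{RG}, the strict transform of $M$ becomes flat after a blowup of $B^0$ centered over $\tau=0$. By semistable reduction \cite{KKMS}, after replacing $\tau$ by $\tau^e$ and making a further proper modification over $\tau=0$, the base becomes a smooth variety $\bar B$ whose special fiber is reduced with simple normal crossings. Pull back the flat family and normalize. We obtain a normal variety $\Gamma$ with two morphisms. The first, $\Gamma\to M$, is proper and is an isomorphism over $\tau\ne0$. The second, $f:\Gamma\to\bar B$, has fibers of dimension $\le N$.

Over $\tau\ne0$ the form $\lambda$ is a section of $f^*\T_{\bar B}^\vee$. We claim that it extends to $\Gamma$. Each component of $\Gamma_0$ dominates a component of $\bar B_0$. At its general point write $\tau=\sigma^j$, where $\sigma$ is a local equation of the component, and take coordinates $u_1,\dots,u_N,\tau$ on $\bar B$. The forms $du_i$ and $d\sigma$ are independent there. Since $\lambda$ is regular modulo $d\sigma$, its coefficients with respect to the $du_i$ are regular. Normality proves the claim.

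So $\lambda$ defines a morphism $\Gamma\to Y$. Let $\Sigma$ be the set over which $\Gamma\to M$ is not an isomorphism. The preimage under $f$ of the triple locus of $\bar B_0$ has codimension $\ge3$. Delete the triple locus from $\bar B$, and add the image of its preimage to $\Sigma$. Then $Y$, with its canonical bracket, is a model, and $\iota$ is \'etale off $\Sigma$.

The preimage under $f$ of the double locus has codimension $\ge2$. It is therefore finite over a general point of $Z$, which gives (b). For (a), choose regular functions $x_i$ on $M$ such that $\theta',x_i,\tau$ are local coordinates. For large $r$ the functions $\theta'$ and $\theta'^rx_i$ are regular on $T^*B\times\C^\times$, and together with $\tau$ they are again coordinates.
\end{proof}

\subsection{Construction of the lift}
Let $\hat\E$ be the completion of $\E(B_2)$ for the order filtration.

\begin{proposition}\label{pfil}
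There are subspaces $V_j\subset\hat\E$, $j\in\mathbb Z$, increasing and stable under transposition, with $V_iV_j\subset V_{i+j}$, such that:

(i) the symbols of the elements of $V_j$ are exactly the symbols of degree $\le j$;

(ii) a function or Lie derivative on $B$ whose symbol has degree $\le j$ lies in $V_j$, and $\partial_t^{-1}\in V_1$.
\end{proposition}
\begin{proof}
On $Y\setminus\Lambda$ consider the DQ-algebra $\A$ of total symbols of operators on relative half-forms. In \'etale coordinates $(u,\tau)$ on $\bar B$, with momenta $\zeta$, its product is
\[
g\star g'=\sum_\alpha\frac{\hbar^{|\alpha|}}{\alpha!}\,\partial_\zeta^\alpha g\;\partial_u^\alpha g' .
\]
Coordinate changes and transposition act by series of differential operators with regular coefficients. So $\A$ is defined in both the Zariski and the analytic topology. Functions on $\bar B$ lift to $\A$, and a section $v$ of $\T_{\bar B}$ lifts to $\hbar\ell_v$. By Lemma \ref{lext}, the analytic sheaf extends across $\Lambda$.

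We claim that every regular function on $M$ lifts to an algebraic section of $\iota^*\A$ over $M\setminus\Sigma$. Given a lift modulo $\hbar^l$, the obstruction to the next step lies in
\[
H^1(M\setminus\Sigma,\O)=H^2_\Sigma(M,\O).
\]
Local cohomology $H^2$ with supports of codimension $\ge3$ vanishes. So a nonzero obstruction has a nonzero germ at every point of some component $Z$ of codimension two.

By Theorem \ref{tloc}, the analytic DQ-algebra extends across $Z$ near some smooth point $z$ of $\Sigma$. There our section extends by Hartogs' theorem and lifts modulo $\hbar^{l+1}$. So the obstruction vanishes analytically at $z$. If $Z=\{x=\tau=0\}$ near $z$, the algebraic germ lies in
\[
\O_z[1/x\tau]\big/\big(\O_z[1/x]+\O_z[1/\tau]\big).
\]
This module injects into the analytic cohomology, as Laurent expansion shows. So the germ is zero, and the claim follows.

Let $(\C^\times)^2$ act by scaling $\tau$, and by scaling $\hbar$ together with the fibers of $T^*B$. A section over $X\times\C^\times$ of weight $(i,m)$ is the same as an expression $\tau^i\hbar^ma$ with $a\in\hat\E$ of order $\le m$.

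Call a section \emph{regular} if the coefficients of its total symbol, in coordinates on $\bar B$, lie in the local ring of the divisor $M_0$. This depends only on that local ring and on its intersection with the function field of $\bar B$. Both are invariant under the torus. Hence weight components of regular sections are regular, as one checks modulo each power of $\hbar$.

Define $a\in V_j$ to mean that $\tau^{ej}\hbar^ma$ is regular, for any $m$ at least the order of $a$. The symbol of such an $a$ has degree $\le j$. Conversely, let $g$ be a symbol of order $m$ and degree $\le j$. Lift $\tau^{ej}g$ by the claim and take the component of weight $(ej,m)$. This proves (i).

For (ii), $M_0$ dominates the part of $Y$ over one component of $\bar B_0$. A rational function or relative vector field on $\bar B$ whose symbol is regular along $M_0$ is therefore regular along that component. Finally, $\tau^{-e}\hbar\partial_t$ is regular with invertible symbol $\theta'$, so its inverse is regular.
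\end{proof}

\begin{proof}[Proof of Theorem \ref{tlift}]
By (i) and \eqref{low}, $V_j$ contains no nonzero element of order $<-j$. So a basic symbol $g$ of order $m$ has a unique symmetric lift $\hat g\in V_{1-m}$. It is obtained by symmetrizing a lift in $V_{\deg g}$, and therefore lies in $V_{\deg g}$.

Uniqueness gives $\widehat{\theta^{\pm1}}=\partial_t^{\pm1}$, and $[\hat g,\hat g']=\widehat{\{g,g'\}}$ for all basic $g,g'$. For functions $f,f'$ and a vector field $v$ on $B_1$ it also gives
\[
\hat f\hat f'=\widehat{ff'},\qquad\tfrac12(\hat f\hat v+\hat v\hat f)=\widehat{fv}.
\]
These identities include the defining relations of $\E(B_1)$. We obtain a homomorphism $\Psi:\E(B_1)\to\hat\E$. It preserves order, symbols and transposition, so it is injective. It maps elements of degree $\le j$ into $V_j$.

It maps them onto $V_j$. Indeed, by (i) we can lower the order of any element of $V_j$ by subtracting such an image. Once the order is below $-j$, nothing remains. This is where the quantum corrections terminate.

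By (ii), the image of $\Psi$ contains $\E(B_2)$. Let $\Phi$ be the restriction of $\Psi^{-1}$. The degree of an operator is at least that of its symbol, so (ii) also gives the assertion on degrees.
\end{proof}

\section{Classification of isomorphisms}

It remains to show that $\Phi$ is invertible and functorial, and that there are no other isomorphisms. We use the center in characteristic $p$, a method due to Tsuchimoto \cite{Ts} and to Belov-Kanel and Kontsevich \cite{BK}.

Call a homomorphism $\E(B_2)\to\E(B_1)$ an \emph{admissible lift} of \eqref{cont} if it preserves order, symbols, transposition and $\partial_t$, and intertwines the two maps $\kappa$ for almost all $k$.

\subsection{The action on the center}

\begin{proposition}\label{padm}
The homomorphism $\Phi$ is admissible.
\end{proposition}
\begin{proof}
By the \emph{leading form} of an element of $\O(X)$ we mean its part of highest degree. Since $M_0$ dominates a component of $\bar B_0$, the leading forms of functions on $B$ have transcendence degree $N$. Choose $g_1,\dots,g_N\in\O(B)$ with algebraically independent leading forms. Then the functions $\tau^{e\deg g_i}g_i$ and $\tau$ are \'etale coordinates at the generic point of that component.

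The rational vector fields $\delta_i=g_i\,\partial/\partial g_i$ form a frame of $\T_{\bar B}$ there. So their symbols have degree $0$, and the leading forms of these symbols and of the $g_i$ are algebraically independent. Write $\delta_i=v_i/J$ with $v_i$ and $J$ regular on $B$. Let $c_1,\dots,c_{2N}$ be the symbols of the $g_i$ and the $v_i$. For almost all $k$ their leading forms remain independent, and the degrees of $J,g_i,v_i$ and of their images under $\Phi$ are unchanged.

Work over such a field $k$. The image of $\Phi$ is dense for the order filtration, so $\Phi$ maps the center into the center. Define an endomorphism $\alpha$ of $\O(X_k)$ by $\Phi\kappa=\kappa\alpha$. If $g$ is a symbol of order $m$, then $\alpha(g)-g$ is a sum of symbols of orders $m-2,m-4,\dots$, because $\Phi$ preserves symbols and transposition. In particular $\deg\alpha(g)\ge\deg g$.

Extend $\Phi$ and the degree to the skew fields of fractions. Theorem \ref{tlift} and \eqref{rel} give $\deg\Phi(\ell_{\delta_i})\le0$. Since $\delta_i^{[p]}=\delta_i$, we have
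\[
\kappa(g_i)=g_i^p,\qquad\kappa(v_i)=J^p(\ell_{\delta_i}^p-\ell_{\delta_i}).
\]
Hence $\deg\alpha(c_i)\le\deg c_i$ for all $i$. By independence of the leading forms, $\deg\alpha(Q)\le\deg Q$ for every $Q\in k[c]$.

A nonzero symbol $g$ is algebraic over $k[c]$, so it divides a nonzero element of $k[c]$. Passing to a component of fixed order, we get $gg'=Q\in k[c]$ with $g'$ a nonzero symbol. Thus
\[
\deg\alpha(g)+\deg\alpha(g')\le\deg g+\deg g',
\]
which forces $\deg\alpha(g)=\deg g$. If $g$ is basic, \eqref{low} now gives $\alpha(g)=g$. Basic symbols generate, so $\alpha=\mathrm{id}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tA}(i)]
We first show that an admissible lift of the identity is the identity. Over $k$ it fixes the center of the skew field of fractions, which is finite over its center. By the Skolem--Noether theorem it is inner, so it preserves degree. It therefore fixes the generators, by the uniqueness statement at the end of Sect.~2.1.

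Composites of admissible lifts are admissible. So the lifts of $(\phi,S)$ and of its inverse are inverse to each other, and admissible lifts are unique and functorial. Adding a constant to $S$ composes $\Phi$ with a translation in $t$, which acts trivially on $\D_h$. Let $\hat\phi$ be the restriction of $\Phi$ to $\D_h(B_2)$. Proposition \ref{padm}, specialized at $h=1$, gives the assertion about centers.
\end{proof}

\subsection{Arbitrary isomorphisms}

\begin{proof}[Proof of Theorem \ref{tA}(ii)]
A closed one-form on $T^*B_2$ is the sum of an exact form and a closed form on $B_2$. So every symplectic isomorphism becomes exact after a translation along the fibers of $T^*B_2$. In view of (i), only the first assertion needs proof.

Let $\beta:\D(B_2)\to\D(B_1)$ be an isomorphism, defined over a ring $R$ smooth over $\mathbb Z$. Over each $k$ it induces an isomorphism $\psi_k$ of cotangent bundles, by $\beta\kappa=\kappa\psi_k^*$. As in \cite{BK,Ti}, $\psi_k$ is symplectic. Indeed, $\beta$ lifts modulo $p^2$, so it preserves the bracket $[\tilde a,\tilde b]/p$ on the center. This bracket is the standard one up to sign, since $[\partial^p,x^p]\equiv-p\pmod{p^2}$.

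The maps $\psi_k$ have bounded complexity. Choose generators $f_i$ of $\O(B_2)$ and vector fields $v_i$ with $\sum df_i\otimes v_i=\mathrm{id}$. Then $v_j^{[p]}=\sum v_j^p(f_i)v_i$. So $\kappa(f_j)$ and $\kappa(v_j)$ are noncommutative polynomials of degree $O(p)$ in the $f_i$ and $\ell_{v_i}$.

Fix a normal crossing compactification of $B_1$. The images of these elements under $\beta$ are logarithmic operators whose order and pole order are at most $pd$, with $d$ independent of $k$. By descending induction on the order, $\psi_k^*f_j$ and $\psi_k^*v_j$ have fiber degree and pole order at most $d$. The same holds for the inverse maps. So, after localizing $R$, all $\psi_k$ are points of one $R$-scheme $\mathsf S$ of finite type that parametrizes symplectic isomorphisms.

For a point $s$ of the generic fiber of $\mathsf S$, embed its residue field in $\C$ over $R$. Make the corresponding isomorphism exact by a fiber translation, and take its admissible lift. These data are defined over a finitely generated $R$-algebra $R_s$ whose spectrum dominates the closure of $s$. Let $Q_s$ be the lift at $h=1$. By Noetherian induction, finitely many of the schemes $\mathrm{Spec}\,R_s$ cover $\mathsf S$, after localizing $R$ again.

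At a closed point of $\mathrm{Spec}\,R_s$ above $\psi_k$ we have $(Q_s^{-1}\beta f)^p=f^p$ for all $f\in\O(B_2)$. So $Q_s^{-1}\beta f$ has order zero, and it equals $f$. Consider the closed subsets of the $\mathrm{Spec}\,R_s$ on which $Q_s=\beta$ on $\O(B_2)$. Their images contain all closed points of $\mathrm{Spec}\,R$. So one of them has a $\C$-point over the given embedding $R\subset\C$.

Specializing there, we obtain an exact $\phi$ with an admissible lift that agrees with $\beta$ on $\O(B_2)$. Finally, an automorphism of $\D(B_2)$ that fixes $\O(B_2)$ changes each $\ell_v$ by an element commuting with $\O(B_2)$, that is, by a function. By \eqref{rel} it is a twist.
\end{proof}

\section{Lagrangian affine spaces without quantization}

Both parts of Theorem \ref{tB} rest on the family of nodal cubics
\begin{equation}\label{cubic}
y=u^2-2x,\quad\eta=u^3-3xu,\qquad\eta^2=g(x,y):=y^3-3x^2y+2x^3 .
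\end{equation}
The curves at $x$ and $-x$ are different, but they have the same irregular type at infinity. We show that a flat connection cannot tell them apart. In rank two, such a connection would be an algebraic solution of the isomonodromy problem of Painlev\'e I \cite{JM}. The argument below works in any rank.

\subsection{The obstruction}

\begin{proposition}\label{pobs}
Let $\varepsilon\in\C^\times$. There is no nonzero algebraic vector bundle with flat connection on $\C^\times_x\times\C_y$ such that $\nabla_y^{2p}-(\varepsilon^2g)^p$ is nilpotent for almost all $k$.
\end{proposition}
\begin{proof}
Suppose there is one. Trivialize it after removing finitely many values of $x$.

(1) \emph{Normal form at infinity.} Let $K$ be an algebraic closure of $\C(x)$. By the Hukuhara--Levelt--Turrittin theorem \cite{Le}, there is a basis over $K((z))$, $z=y^{-1/m}$, in which
\[
y\nabla_y=y\partial_y+Q+A_0 .
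\]
Here $Q$ is diagonal with entries in $z^{-1}K[z^{-1}]$. The matrix $A_0$ has entries in $K$ and commutes with $Q$, and no two of its eigenvalues differ by a nonzero element of $\frac1m\mathbb Z$.

Write $\nabla_x=\partial_x+A'$ in this basis. Flatness reads
\[
y\partial_yA'+[Q+A_0,A']=\partial_x(Q+A_0).
\]
Comparison of leading terms shows that $A'$ preserves the eigenspaces of $Q$. Then, for $j\ne0$, the coefficient of $z^j$ satisfies $(\mathrm{ad}A_0-j/m)A'_j=\partial_xQ_j$. So the pole of $A'$ is no worse than that of $\partial_xQ$.

Truncate the change of basis at a high order. The connection matrices become $Q+O(1)$ and $A'+O(1)$, and are now rational in $z$ and algebraic in $x$. The change of basis and its inverse grow at most polynomially in $y$. These estimates are uniform along any compact path in the $x$-line that avoids a certain finite set.

(2) \emph{The exponents.} Fix a general value of $x$. The connection in $y$ is $y\partial_y+Q+A$, where $A$ has entries in $R[[z]]$ for a finitely generated ring $R$. Invert in $R$ the integer $m$ and the leading coefficients of the nonzero differences of entries of $Q$.

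The connection can then be made block diagonal over $R[[z]]$ by a matrix $1+H$ with $H$ off-diagonal. The equation to solve is
\[
[Q,H]=-y\partial_yH-(A+AH)_{\rm off}+H(A+AH)_{\rm diag},
\]
and iteration solves it because $(\mathrm{ad}\,Q)^{-1}$ raises the order in $z$.

Let $Q_i$ be the entry of $Q$ on one block. Over $k$, the operator $y^p\nabla_y^p=(y\nabla_y)^p-y\nabla_y$ equals $Q_i^p+O(1)$ on this block. By hypothesis its eigenvalues are $\pm(\varepsilon y\sqrt g)^p$. So $Q_i$ is the polar part of $\pm\varepsilon y\sqrt g$. That is,
\[
Q_i=\pm y\partial_yq,\qquad q=\varepsilon\big(\tfrac25y^{5/2}-3x^2y^{1/2}\big).
\]

(3) \emph{Transport from $x_0$ to $-x_0$.} Choose a general $x_0$ and a path from $x_0$ to $-x_0$ that avoids the finite set. Parallel transport along it is an entire invertible matrix function $G(y)$. It intertwines the connections on the lines $x=x_0$ and $x=-x_0$. By (1) and (2), $A'=O(|y|^{1/2})$. Hence $\|G(y)\|\le\exp(C|y|^{1/2})$ for large $y$.

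The function $q$ is the same at $x_0$ and at $-x_0$. Write it as $\frac25\varepsilon\tilde y^{5/2}$, where $\tilde y\sim y$ is a coordinate at infinity. Then $\mathrm{Re}\,q=0$ on five rays in the $\tilde y$-plane, at angles $2\pi/5$ from one another. On these rays $|e^{\pm q}|=1$, and removing the exponential factors leaves an equation with coefficients $O(1/y)$. So the fundamental matrices of both connections, and their inverses, grow at most polynomially on the rays. The same is then true of $G$.

By the Phragm\'en--Lindel\"of principle, $G$ grows polynomially in all five sectors. So $G$ is a polynomial, and its determinant is a nonzero constant. The two connections are therefore algebraically isomorphic, and their operators $\nabla_y^p$ are conjugate for almost all $k$. This gives $g(x_0,y)=g(-x_0,y)$. But the two sides differ by $4x_0^3\ne0$.
\end{proof}

\begin{lemma}\label{lcoh}
Let $\M$ be a $\D(\C^n)$-module with arithmetic support $L$. Suppose $L$ is finite and surjective over a nonempty affine open set $B'\subset\C^n$. Then $\M|_{B'}$ is a nonzero vector bundle with flat connection.
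\end{lemma}
\begin{proof}
Choose a good filtration. By generic freeness, $\mathrm{gr}\,\M$ commutes with reduction for almost all $k$. The module $\M_k|_{B'}$ is nonzero. It is finite over the center, and hence over $\O(B'_k)$. So its characteristic variety is the zero section, and the same holds for $\M|_{B'}$.
\end{proof}

\subsection{Construction of the examples}

\begin{proof}[Proof of Theorem \ref{tB}(i)]
Add $\xi=-6xu$ to \eqref{cubic}. Then
\[
\xi\,dx+\eta\,dy=dS,\qquad S=\tfrac25u^5-2xu^3 .
\]
So for $x\ne0$ we have a closed Lagrangian surface $L'\subset T^*(\C^\times\times\C)$ with coordinates $(x,u)$. It is finite over the base.

We fill in a line over $x=0$ by following a point of the cubic to infinity. Put
\begin{gather*}
u=x^{-1}+xv,\qquad w=y+2x-x^{-2},\\
S_0=\tfrac25x^{-5}+x^{-3}w+\tfrac34x^{-1}w^2-2x^{-2}-3w .
\end{gather*}
Then $S-S_0=xv^3+\frac54x^3v^4+\frac25x^5v^5-3x^2v^2-2x^4v^3$. Its differential is $\alpha\,dx+\beta\,dw$, where
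\begin{equation}\label{plane}
\begin{aligned}
w&=2v+x^2v^2,\\
\alpha&=v^3+\tfrac34x^2v^4-6xv^2-2x^3v^3,\\
\beta&=\tfrac32xv^2+x^3v^3-3x^2v .
\end{aligned}
\end{equation}

The Lagrangian map $(x,v)\mapsto(x,w;\alpha,\beta)$ is a closed embedding of $\C^2$ in $T^*\C^2$. Indeed, it is one over $x\ne0$, so $\C[x,w,\alpha,\beta]$ contains $x^jv$ for some $j$. This ring also contains
\[
x\beta+\tfrac12w=(1+x^2w-3x^3)\,v .
\]
Since $x^j$ and $1+x^2w-3x^3$ generate the unit ideal of $\C[x,w]$, it contains $v$.

Let $L$ be the image, and suppose that $\M$ has arithmetic support $L$. By Lemma \ref{lcoh}, $\M$ is a nonzero flat bundle over $x\ne0$. Twist it by $dS_0$ and pass to the coordinates $(x,y)$. The support becomes $L'$, on which $\eta^2=g$. This contradicts Proposition \ref{pobs}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tB}(ii)]
We use Alp\"oge's counterexample to the Jacobian conjecture, and its conversion into a Poisson map in four variables, which is due to Long \cite{Lo}. On $\C^4$ with coordinates $(x,q,z,r)$ put $T=x^{-1}+q-xz/3$ and
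\[
c=2x-3x^2q,\qquad b=2x^{-1}+4T-3cT^2,\qquad a=x^{-1}T+T^2-cT^3 .
\]
These are polynomials. With $s=q-xz/3$,
\begin{align*}
a&=(1+xs)^3z+s^2(1+xs)(4+3xs),\\
b&=s+3x(1+xs)^2z+3xs^2(4+3xs).
\end{align*}
Also $da\wedge db\wedge dc=2x^{-3}dx\wedge dT\wedge dc=2\,dx\wedge dz\wedge dq$. So $F=(a,b,c,r)$ is \'etale. Regard its target as $T^*\C^2$, with base $(b,r)$ and momenta $(a,c)$, and pull the symplectic form back to the source.

The bracket of two functions $f,f'$ of $(x,q,z)$ is a constant multiple of the Jacobian of $(f,f',c)$. Hence
\[
\{x,q\}=0,\qquad\{x,z\},\{q,z\}\in\C[x,q],\qquad\{x,r\},\{q,r\}\in\C[x,q,z].
\]
So the flows of $x$ and $q$ are polynomial, and they act simply transitively on the fibers of $(x,q)$. A section can be corrected to a Lagrangian section, because closed two-forms on $\C^2$ are exact. Thus the source is also $T^*\C^2$, with base $(x,q)$.

The product of source and target, with the sign of the form reversed on the source, is $T^*\C^4$ with base $(x,q,b,r)$. The map
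\[
\pi(m,m')=m'-F(m)
\]
is a trivial polynomial fiber bundle. Its fibers are the translates of the graph of $F$, so they are Lagrangian. Its flows are incomplete, because $F$ has degree three and cannot be a covering of $\C^4$. Translations come from automorphisms of $\D(\C^4)$ compatible with $\kappa$, so it suffices to treat the graph.

Over the set $c(x,q)\ne0$ the graph is finite, because $T$ satisfies a quadratic equation there. By Lemma \ref{lcoh}, a module supported on the graph gives a nonzero flat bundle on this set. Restrict it to the surface $c=-\frac13$, $r=0$, which has coordinates $x'=-1/x$ and $y=b+4$. With $u=T+2$, over this surface we have
\[
y=u^2-2x',\qquad a+b+\tfrac83=\tfrac13(u^3-3x'u).
\]
After a twist by $(b+\frac83)\,db$, this contradicts Proposition \ref{pobs} with $\varepsilon=\frac13$.
\end{proof}

An endomorphism of $\D(\C^2)$ that induced $F^*$ on the centers would make $\D(\C^2)$ a bimodule supported on the graph of $F$. So there is no such endomorphism, and Theorem \ref{tA}(i) does not extend from isomorphisms to \'etale maps.

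\end{document}
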